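# Dual Artin groups are Artin groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $W$ be any Coxeter group of finite rank and $c$ any Coxeter element. We prove that the dual Artin group defined by the noncrossing partitions $[1,c]$ is canonically isomorphic to the Artin group of $W$. We then prove that the interval complex of $[1,c]$ is homotopy equivalent to the Salvetti complex. We also prove that $[1,c]$ is EL-shellable. No lattice property is assumed.

## 1. Introduction

Let $(W,S)$ be a Coxeter system with $S=\{s_1,\dots,s_n\}$ and arbitrary Coxeter matrix $(m_{ij})$. Let $A$ be its Artin group, with generators $\mathbf s_i$, and put $c=s_1\cdots s_n$. Let $T$ be the set of reflections and $|w|$ the length of $w$ with respect to $T$. Write $x\le z$ if $|x|+|x^{-1}z|=|z|$. The *noncrossing partitions* are the elements of $NC=[1,c]$.

Call a sequence $(x_1,\dots,x_d)$ *noncrossing* if $x_1\cdots x_d\in NC$ and $|x_1\cdots x_d|=\sum|x_i|$. The *interval complex* $K$ has one $d$-simplex for each noncrossing sequence of $d$ nontrivial elements. Faces are obtained by deleting the first or last entry, or by multiplying two neighbours. The fundamental group of $K$ is the *dual Artin group*
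$$A_c=\big\langle\,[u],\ u\in NC\ \big|\ [x][y]=[xy]\text{ for }(x,y)\text{ noncrossing}\,\big\rangle .$$
For $J\subseteq S$, let $c_J$ be the subword of $c$ on $J$, and let $K_J\subseteq K$ be the interval complex of $(W_J,c_J)$.

Ingalls and Thomas [IT] used quiver representations to study $NC$ beyond finite type. In finite type, $NC$ presents the Artin group and builds its classifying space. The *dual Artin isomorphism conjecture* asserts that $A_c\cong A$ in every type. This conjecture, the homotopy type of $K$, and the shellability of $NC$ are central questions of the dual approach to Artin groups; see [Pa], [DPS, §1.1] and [OB]. We settle all three.

**Theorem A.** *For every $(W,c)$, the assignment $\mathbf s_i\mapsto[s_i]$ defines an isomorphism $A\to A_c$.*

**Theorem B.** *For every $(W,c)$, the complex $K$ deformation retracts onto the finite subcomplex $X=\bigcup_{W_J\text{ finite}}K_J$. Hence $K$ is homotopy equivalent to the Salvetti complex of $A$.*

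**Theorem C.** *For every $(W,c)$, the poset $NC$ has an EL-labelling. The proper part of every interval of rank $k\ge 2$ is homotopy equivalent to a wedge of $(k-2)$-spheres.*

### Previous results

Theorem A was known in the following cases:

- finite type [BKL, BW, Be1];
- free groups [Be2];
- affine type [MS];
- rank three [DPS];
- certain combinations of these, by Resteghini (see [OB]);
- all $m_{ij}\ge4$, by O'Brien in 2026 [OB].

The retraction in Theorem B is a main step in Paolini and Salvetti's proof of the affine $K(\pi,1)$ conjecture [PS]. Delucchi, Paolini and Salvetti [DPS] constructed it in rank three and proposed a programme for the general case. EL-shellability was known in finite type [ABW], affine type [PS] and rank three [DPS]. Those papers label a cover $x\lessdot xt$ by $t$, whereas our labels are signed roots.

A proof of the general $K(\pi,1)$ conjecture was announced by OpenAI in 2026. As reported in [OB, We], it does not use dual Artin groups. Our proofs do not use it.

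### Consequences

1. The group $A_c$ and the homotopy type of $K$ do not depend on $c$.
2. If $NC$ is a lattice, then $A_c$ is a Garside group (with possibly infinitely many simple elements) and $K$ is aspherical; see [DPS]. So the lattice property alone now implies that $A$ is Garside and satisfies the $K(\pi,1)$ conjecture.
3. $K$ is aspherical if and only if the $K(\pi,1)$ conjecture holds for $W$. Granting the announced proof, $K$ is always a classifying space for $A$, even when $NC$ is not a lattice.
4. For an acyclic quiver, complete exceptional sequences correspond to shortest reflection factorizations of $c$ [IT, IS]. So its Artin group is generated by the exceptional indecomposable representations, subject only to the relations that all complete exceptional sequences have the same product.

### Method

We use two tools that appear in [IT], the Euler form and stability weights $\theta$, directly on the root system. Each factorization of $c$ determines an open cone of weights. A count with Dyer's twisted length [Dy2] shows that no wall crossed by the factorization cuts this cone (Lemma 3.1). This yields canonical lifts of noncrossing partitions to Mikado braids, and Theorem A follows. The link between dual generators and Mikado braids was found in finite type by Digne and Gobet [DG].

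For Theorem B, the cones reduce the problem to one subcomplex for each $\theta$. We treat these by Morse theory in the style of [BB], deforming the height function until the answer is visible. For finite $W$, these subcomplexes should be compared with the triangulations of the permutahedron in [DSW, TP].

## 2. Roots and the Euler form

Let $V$ have basis $\alpha_1,\dots,\alpha_n$ and symmetric form $(\alpha_i,\alpha_j)=-2\cos(\pi/m_{ij})$. When $m_{ij}=\infty$ we allow any value $\le-2$, so that the setting passes to reflection subgroups.

Let $\Phi=\Phi^+\sqcup\Phi^-$ be the root system. Write $s_\beta$ for the reflection in $\beta$, and $\beta_t$ for the positive root of $t\in T$. Let $\operatorname{ht}$ be the sum of the coordinates. Since $(\gamma,\gamma)=2$, every positive root has height at least $1$. For $\theta\in V^*$ and $w\in W$, write $\theta w=\theta\circ w$.

The *roots of a word* $s_{i_1}\cdots s_{i_l}$ are $\gamma_j=s_{i_1}\cdots s_{i_{j-1}}\alpha_{i_j}$. For a reduced word of $w$, they list the inversion set $N(w)=\Phi^+\cap w\Phi^-$.

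We use Dyer's theorem [Dy1]. Let $W'$ be a reflection subgroup, and let $\Phi'$ be the set of roots whose reflections lie in $W'$. There is a unique set $\Delta'\subseteq\Phi^+$ of *canonical roots* whose reflections generate $W'$ and such that
$$(a,b)\in\{-2\cos(\pi/m):m\ge2\}\cup(-\infty,-2]\qquad(a\ne b\in\Delta').\tag{2.1}$$
These reflections are Coxeter generators of $W'$, and $\Phi'=W'\Delta'$. The roots in $\Phi'\cap\Phi^+$ are nonnegative combinations of $\Delta'$. A subgroup generated by two distinct reflections has two canonical roots.

A *factorization* of $u\in NC$ is a tuple $F=(t_1,\dots,t_k)$ of $k=|u|$ reflections with product $u$. A *Hurwitz move* replaces neighbours $(t,t')$ by $(t',t'tt')$ or by $(tt't,t)$. These moves show that every subsequence of a factorization of $c$ is the beginning of another one. We have $|c|=n$, and **Hurwitz moves connect all factorizations of $c$** ([IS, Theorem 1.4]; see also [BDSW]).

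To $F$ we attach its roots, partial products and *edge vectors*:
$$\beta_i=\beta_{t_i},\qquad u_i=t_1\cdots t_i,\qquad e_i=u_{i-1}\beta_i .$$
Left multiplication of $u$ by $s_{e_i}$ deletes $t_i$, so $s_{e_i}\le u$. Call $F$ *$\theta$-positive* if $\theta(e_i)>0$ for all $i$.

The *Euler form* is defined by
$$\langle\alpha_i,\alpha_j\rangle=\begin{cases}(\alpha_i,\alpha_j)&i<j,\\1&i=j,\\0&i>j.\end{cases}$$
Thus $\langle\nu,\nu'\rangle+\langle\nu',\nu\rangle=(\nu,\nu')$. Replacing $c$ by $c^{-1}$ transposes this form and reverses factorizations.

**Lemma 2.1.** *Let $F$ be a factorization of $u\in NC$.*

*(a) $\langle\beta_j,\beta_i\rangle=0$ for $i<j$.*

*(b) $\langle\beta_i,e_j\rangle=\delta_{ij}$. The $\beta_i$ and the $e_i$ are bases of one subspace $V_u$, which depends only on $u$.*

*(c) $\langle\nu,u\nu'\rangle=-\langle\nu',\nu\rangle$ for $\nu,\nu'\in V_u$.*

*Proof.* (a) We may assume $u=c$. The property holds for $(s_1,\dots,s_n)$. Hurwitz moves preserve it, because $\langle s_\gamma\beta,\gamma\rangle=\langle\beta,s_\beta\gamma\rangle=-\langle\gamma,\beta\rangle$.

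(b) The vector $e_j-\beta_j$ lies in the span of $\beta_1,\dots,\beta_{j-1}$, which settles the case $i\ge j$. For $i<j$ put $\nu=t_{i+1}\cdots t_{j-1}\beta_j$. By (a),
$$\langle\beta_i,e_j\rangle=\langle\beta_i,t_i\nu\rangle=-\langle\nu,\beta_i\rangle=0 .$$
The span of the $\beta_i$ is the common kernel of the $n-k$ independent functionals $\langle\beta,\cdot\rangle$, where $\beta$ runs over the roots of a fixed factorization of $u^{-1}c$. So it does not depend on $F$.

(c) Telescoping gives $u\nu'=\nu'-\sum_j(\beta_j,\nu')e_j$. Now apply $\langle\beta_i,\cdot\rangle$. ∎

For a factorization $F$ of $c$, the weights $\theta$ for which $F$ is $\theta$-positive therefore form the open simplicial cone
$$C(F)=\sum_i\mathbb R_{>0}\,\langle\beta_i,\cdot\rangle\subset V^*.$$

## 3. Proof of Theorem A

For $\theta\in V^*$ and a word $s_{i_1}\cdots s_{i_l}$ with roots $\gamma_j$ and product $w$, put
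$$f_\theta(w)=\sum_j\operatorname{sgn}\theta(\gamma_j)\;s_{\gamma_j}\in\mathbb Z T .$$
Here $\operatorname{sgn}0=0$, and $W$ acts by conjugation on the free abelian group $\mathbb ZT$.

Call $\theta$ *generic* if it vanishes on no root. Generic weights are dense. For generic $\theta$ we also define the Mikado braid (a construction of Dyer; see [DG])
$$b_\theta(w)=\prod_j\mathbf s_{i_j}^{\operatorname{sgn}\theta(\gamma_j)}\in A .$$

Both expressions depend only on $w$. A subword $ss$ contributes two opposite roots, whose contributions cancel. A braid move reverses a list of $m$ roots lying in angular order in an open half-plane. This leaves $f_\theta$ unchanged. The signs change at most once along the list, so the equality needed for $b_\theta$ is a rearrangement of the braid relation.

Concatenating words gives
$$f_\theta(ww')=f_\theta(w)+w\cdot f_{\theta w}(w'),\qquad b_\theta(ww')=b_\theta(w)\,b_{\theta w}(w').\tag{3.1}$$
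The sum of the coefficients of $f_\theta(w)$ is the *twisted length* $\ell_\theta(w)=\sum_{\gamma\in N(w)}\operatorname{sgn}\theta(\gamma)$.

For a reflection $t\le c$, let $\Theta(t)$ be the set of $\theta$ such that, for every $\gamma\in N(t)$,
$$\theta(\gamma)>0\ \text{ if }\langle\beta_t,\gamma\rangle>0,\qquad\theta(\gamma)<0\ \text{ if }\langle\beta_t,\gamma\rangle\le0.\tag{3.2}$$

**Lemma 3.1 (sign lemma).** *Let $F=(t_1,\dots,t_n)$ be a factorization of $c$, and let $\theta\in C(F)$. Then $\theta$ is positive on $N(c)$, and $\theta u_{i-1}\in\Theta(t_i)$ for every $i$.*

*Proof.* The map $\gamma\mapsto\gamma^*=-t_i\gamma$ is an involution of $N(t_i)$, and
$$\gamma+\gamma^*=(\gamma,\beta_i)\beta_i .$$
So $(\gamma,\beta_i)>0$, and $\beta_i$ is the only fixed point.

Let $\theta\in C(F)$ be generic. The weight $\theta u_{i-1}$ is positive on $\beta_i$, hence on at least one member of each pair $\{\gamma,\gamma^*\}$. Therefore $\ell_{\theta u_{i-1}}(t_i)\ge1$. As $N(c)$ has $n$ elements,
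$$n\ \ge\ \ell_\theta(c)=\sum_{i=1}^n\ell_{\theta u_{i-1}}(t_i)\ \ge\ n .$$
Equality holds throughout. So $\theta>0$ on $N(c)$, and
$$\theta(u_{i-1}\gamma)\,\theta(u_{i-1}\gamma^*)<0\qquad\text{for }\gamma\in N(t_i)\setminus\{\beta_i\}.$$

By density, the weak forms of these inequalities hold on the whole open cone $C(F)$. They are in fact strict there. A nonzero linear form changes sign near any of its zeros, and so does a product of two nonproportional linear forms. Thus $\theta(u_{i-1}\gamma)$ and $\theta(u_{i-1}\gamma^*)$ have constant, opposite signs on $C(F)$.

To find these signs, use the weight $\theta_i=\langle\beta_i,\cdot\rangle$. It lies in the closure of $C(F)$, and $\theta_iu_{i-1}=\theta_i$ by Lemma 2.1(a). If $\theta(u_{i-1}\gamma)<0$ on $C(F)$, then $\theta_i(\gamma)\le0$. Otherwise $\theta_i(\gamma^*)\le0$, and then $\theta_i(\gamma)\ge(\gamma,\beta_i)>0$. This is (3.2). ∎

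In particular $\Theta(t)\neq\emptyset$. Define $b(t)=b_\theta(t)$ and $f(t)=f_\theta(t)$ for any generic $\theta\in\Theta(t)$. A reduced word for $t$ only involves the signs (3.2), so the choice of $\theta$ is irrelevant.

Given a factorization $F$ of $c$, choose a generic $\theta\in C(F)$. Lemma 3.1 and (3.1) give
$$b(t_1)\cdots b(t_n)=b_\theta(c)=\mathbf s_1\cdots\mathbf s_n,\qquad\sum_iu_{i-1}\cdot f(t_i)=\sum_{\gamma\in N(c)}s_\gamma .\tag{3.3}$$

For $u\in NC$ with factorization $(t_1,\dots,t_k)$, put
$$b(u)=b(t_1)\cdots b(t_k),\qquad f(u)=\sum_i u_{i-1}\cdot f(t_i).$$
These do not depend on the factorization: append a fixed factorization of $u^{-1}c$ and cancel in (3.3). Consequently, for noncrossing $(x,y)$,
$$b(xy)=b(x)b(y),\qquad f(xy)=f(x)+x\cdot f(y).\tag{3.4}$$

**Proof of Theorem A.** We first recall why the canonical map $A\to A_c$ exists and is onto. For a noncrossing pair of reflections, $[t][t']=[t'][t'tt']=[tt't][t]$. So $t\mapsto[t]$ commutes with Hurwitz moves. By transitivity, the $[s_i]$ generate $A_c$. If $i<j$ and $m_{ij}<\infty$, then $m_{ij}$ successive moves in one direction fix $(s_i,s_j)$. They therefore fix $([s_i],[s_j])$, and this is the braid relation.

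By (3.4), $[u]\mapsto b(u)$ defines a homomorphism $A_c\to A$. It sends $[s_i]$ to $\mathbf s_i$, so it is a left inverse of the canonical surjection. ∎

The inverse is explicit. To compute $b(t)$, take any reduced word for $t$. Give its $j$-th letter the exponent $+1$ if $\langle\beta_t,\gamma_j\rangle>0$, and $-1$ otherwise.

For the rest of the paper, put
$$\Theta(u)=\{\theta\in V^*:f_\theta(u)=f(u)\}\qquad(u\in NC).$$
This set contains $C(F)$ whenever $u$ is a partial product of a factorization $F$ of $c$. Taking a generic weight in $C(F)$ shows that $\Theta(u)$ is defined by prescribing a nonzero sign on each root of $N(u)$. So it is a nonempty open convex cone. Also $\ell_\theta(u)=|u|$ for $\theta\in\Theta(u)$. Comparing (3.1) with (3.4) gives the following rule.

**Two out of three.** *For noncrossing $(x,y)$, any two of the conditions $\theta\in\Theta(x)$, $\theta x\in\Theta(y)$, $\theta\in\Theta(xy)$ imply the third.*

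## 4. The subgroups $W_u$

For $u\in NC$, let $W_u$ be the subgroup generated by the reflections $t\le u$. Let $\Phi_u$ be its set of roots and $\Delta_u$ its set of canonical roots.

The first assertion below is a recent theorem of Wegener [We], building on Hubery and Krause [HK]. We include a direct proof from the sign lemma, using a height reduction in the spirit of [IS].

**Proposition 4.1.** *Every $u\in NC$ has a factorization whose set of roots is $\Delta_u$. Such a factorization is $\theta$-positive for all $\theta\in\Theta(u)$.*

We call such a factorization *simple*. It is a reduced word in $W_u$, so its edge vectors form the set $N(u)\cap\Phi_u$.

*Proof.* **Step 1: pairs.** Let $(t,t')$ be a noncrossing pair of reflections, and let $a,b$ be the canonical roots of the dihedral group they generate. The Hurwitz orbit of $(t,t')$ consists of all pairs of reflections in this group with product $tt'$. We claim that it contains $(s_a,s_b)$ or $(s_b,s_a)$.

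This is clear if the group is infinite or has order $4$. Suppose it has order $2m$ with $3\le m<\infty$. After Hurwitz moves, we may assume $\beta_t\notin\{a,b\}$. Then $N(t)$ contains both angular neighbours of $\beta_t$ in the dihedral root system.

In the dual plane, consider the sector $\{\theta(e_1)>0,\ \theta(e_2)>0\}$. Each of its points extends to a weight in $C(F)$, where $F$ is a factorization of $c$ beginning with $(t,t')$. By Lemma 3.1, the walls of the two neighbours do not cut the sector. Since the wall of $e_1=\beta_t$ bounds it, the sector is a single chamber. Hence $tt'=s_{e_2}s_{e_1}$ is a rotation by $\pm2\pi/m$, which proves the claim.

Hurwitz moves preserve $|(\beta_t,\beta_{t'})|$. So $-|(\beta_t,\beta_{t'})|$ lies in the set in (2.1).

**Step 2: reduction.** Fix a Hurwitz orbit of factorizations of $u$. Call a member *low* if the total height of its roots exceeds the infimum over the orbit by less than $1$. In a dihedral system, a positive root other than $a,b$ has both coefficients at least $1$. So, by Step 1, neighbouring roots in a low factorization are the canonical roots of their dihedral group. In particular their product is $\le0$.

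We claim that $(\beta_i,\beta_j)\le0$ for all $i<j$ in a low factorization. Otherwise take a counterexample with $j-i$ minimal. Then $j-i\ge2$, and $\kappa=(\beta_i,\beta_j)\ge1$ by Step 1. Since
$$t_i\beta_j+t_j\beta_i=(1-\kappa)(\beta_i+\beta_j),$$
one of the two roots on the left is negative. Using the symmetry $c\leftrightarrow c^{-1}$, assume $\beta_j\in N(t_i)$.

Extend $(t_i,\dots,t_j)$ to a factorization $F$ of $c$. Since $\langle\beta_i,\beta_j\rangle>0$, Lemma 3.1 gives $\theta(\beta_j)>0$ on $C(F)$. Passing to the closure gives $\langle\beta_{j-1},\beta_j\rangle\ge0$. So $(\beta_{j-1},\beta_j)=0$. Swapping $t_{j-1}$ and $t_j$ now contradicts minimality.

By (2.1), the roots of a low factorization are the canonical roots of the subgroup generated by any member of the orbit.

**Step 3: uniqueness.** Let $\Delta$ and $\Delta'$ be obtained in this way from two orbits. The edge vectors $e_i$ of the first factorization lie in $N(u)$. They are positive on a cone $C(F)\subseteq\Theta(u)$, hence on all of $\Theta(u)$.

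For $\beta\in\Delta'$, the weight $\langle\beta,\cdot\rangle$ lies in the closure of $\Theta(u)$. So $\langle\beta,e_i\rangle\ge0$. By Lemma 2.1(b), these numbers are the coordinates of $\beta$ in the basis $\Delta$. By symmetry, $\Delta$ and $\Delta'$ span the same cone, so they are equal. Thus all factorizations of $u$ generate the same subgroup, which is $W_u$. ∎

It follows that $[1,u]$ is the noncrossing partition poset of $(W_u,u)$. Its Euler form is the restriction of ours to $V_u$. Also $W_{c_J}=W_J$.

Call $u\in NC$ *sincere* if $u\not\le c_J$ for all $J\ne S$.

**Lemma 4.2.**

*(a) $N(c)\cap\Phi_v\subseteq N(v)$ for every $v\in NC$.*

*(b) Let $u$ be sincere and $v=cu^{-1}$. Then $c^{-1}\Phi_v^+\subseteq\Phi^+$, and $-v^{-1}e\in N(u)$ for all $e\in N(v)\cap\Phi_v$.*

*(c) $NC\cap W_J=[1,c_J]$.*

*Proof.* (a) Let $\gamma\in\Phi_v$ be the $j$-th edge vector of $(s_1,\dots,s_n)$. Then $\langle\cdot,\gamma\rangle$ is the $j$-th coordinate function. Lemma 2.1(c) gives $\langle v^{-1}\gamma,\gamma\rangle=-1$, so $v^{-1}\gamma$ is negative.

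(b) Suppose there is a root $\gamma$ as in (a). It is an edge vector of a simple factorization of $v$, so $s_\gamma\le v$. Hence $u\le s_\gamma c=c_{S\setminus\{s_j\}}$, a contradiction. This proves the first claim. For the second, $-v^{-1}e$ is positive, and $u^{-1}(-v^{-1}e)=-c^{-1}e$ is negative.

(c) If $u$ is sincere, then (b) shows that $N(u)$ spans $V_v\oplus V_u=V$. So $u$ lies in no proper standard parabolic subgroup. Given $u\in NC\cap W_J$, choose $I$ minimal with $u\le c_I$. Then $u$ is sincere in $W_I$ and lies in $W_{I\cap J}$. So $I\subseteq J$ and $u\le c_J$. The other inclusion is clear. ∎

For $\theta\in\Theta(u)$, define the subposet
$$\Pi_\theta(u)=\{z\le u:\theta\in\Theta(z)\}.$$
By two out of three, its interval from $x$ to $z$ is $x\,\Pi_{\theta x}(x^{-1}z)$.

**Lemma 4.3.** *Let $\theta\in\Theta(u)$.*

*(a) If $u$ is sincere and $v=cu^{-1}$, then $\theta v^{-1}\in\Theta(v)$.*

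*(b) $\Pi_\theta(u)$ is the set of partial products of the $\theta$-positive factorizations of $u$. In particular, it can be computed in $(W_u,u)$ from $\theta|_{V_u}$.*

*Proof.* Suppose first that $u$ is sincere. Let $E$ be a simple factorization of $v$. Let $F$ be any $\theta$-positive factorization of $u$; one exists by Proposition 4.1.

For an edge vector $e$ of $E$, Lemma 4.2(b) shows that all weights in $\Theta(u)$ have the same sign on $v^{-1}e$. Testing with $\theta'v$ for $\theta'\in C(EF)$ shows that this sign is positive. Hence $\theta v^{-1}\in C(EF)$. Lemma 3.1 now gives (a). It also shows that the partial products of $F$ lie in $\Pi_\theta(u)$.

For general $u$, the last conclusion follows by working in the subgroup $W_I$ in which $u$ is sincere. Indeed, for $t\in W_I$ the conditions (3.2) are the same in $W_I$ as in $W$.

Conversely, let $z\in\Pi_\theta(u)$. Then $\theta z\in\Theta(z^{-1}u)$. Simple factorizations of $z$ and $z^{-1}u$ concatenate to a $\theta$-positive factorization of $u$. ∎

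## 5. Reduction of Theorem B to a single weight

Put $\partial K=\bigcup_{J\ne S}K_J$. Let $\widehat K$ be the cover of $K$ with deck group $W$. Its simplices are the tuples $\sigma=(w_0,\dots,w_d)$ whose steps $w_{i-1}^{-1}w_i$ are nontrivial and form a noncrossing sequence. Such a simplex lies over $\partial K$ exactly when $w_0^{-1}w_d$ is not sincere. Put
$$\Theta(\sigma)=\{\theta:\theta w_{i-1}\in\Theta(w_{i-1}^{-1}w_i)\text{ for all }i\}.$$
This set is open and convex. It is nonempty by Lemma 3.1. By two out of three, it can only grow when we pass to a face. So
$$\widehat K_\theta=\{\sigma:\theta\in\Theta(\sigma)\}$$
is a subcomplex. It is a simplicial complex, because $\ell_\theta$ strictly increases along its edges.

Let $L_\theta$ be the component of $\widehat K_\theta$ containing the vertex $1$. Let $\partial L_\theta$ be its part lying over $\partial K$. The component containing $w$ is $wL_{\theta w}$.

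**Proposition 5.1.** *If $W$ is infinite, then $H_*(L_\theta,\partial L_\theta;\mathbb Z)=0$ for every $\theta\in V^*$.*

We prove this in §6.

**Proof of Theorem B, assuming Proposition 5.1.** If $W$ is finite then $X=K$, so let $W$ be infinite. Let $\widetilde K$ be the universal cover of $K$, and let $\partial\widetilde K$ and $\widetilde K_\theta$ be the preimages of $\partial K$ and $\widehat K_\theta$. Give each simplex of $\widetilde K$ the cone of its image in $\widehat K$.

Any edge loop in $\widehat K_\theta$ lies in $\widehat K_{\theta'}$ for a nearby generic $\theta'$. There an edge $(w,wu)$ satisfies $b(u)=b_{\theta'}(w)^{-1}b_{\theta'}(wu)$. By Theorem A, the loop is trivial in $\pi_1K$. Thus $\widetilde K_\theta$ is a disjoint union of copies of components of $\widehat K_\theta$. Proposition 5.1 gives
$$H_*(\widetilde K_\theta,\widetilde K_\theta\cap\partial\widetilde K)=0\qquad\text{for all }\theta.\tag{5.1}$$

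Consider the sheaves $\mathcal F_d=\bigoplus_\sigma\mathbb Z_{\Theta(\sigma)}$ on $V^*\cong\mathbb R^n$. Here $\sigma$ runs over the $d$-simplices of $\widetilde K$ outside $\partial\widetilde K$, and $\mathbb Z_U$ is the constant sheaf on $U$ extended by zero. The simplicial boundary makes $\mathcal F_\bullet$ a bounded complex. Its stalks compute the groups (5.1), so it is exact.

Compactly supported cohomology commutes with direct sums [Iv, Chapter III]. For a nonempty open convex subset of $\mathbb R^n$ it is $\mathbb Z$ in degree $n$ and zero otherwise, compatibly with inclusions. Hence $H^q_c(V^*;\mathcal F_d)$ is $C_d(\widetilde K,\partial\widetilde K)$ for $q=n$ and zero otherwise. The hypercohomology spectral sequence has one row and converges to zero. So $C_\bullet(\widetilde K,\partial\widetilde K)$ is exact.

This is a bounded complex of free $\mathbb Z[\pi_1K]$-modules, so it is contractible. Therefore $H_*(K,\partial K;M)=0$ for every local system $M$. The same holds for $(K_J,\partial K_J)$ whenever $W_J$ is infinite.

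By Lemma 4.2(c), $K_I\cap K_J=K_{I\cap J}$. So $K$ is built from $X$ by attaching each such $K_J$ along $\partial K_J$, in order of increasing $|J|$. By excision, $H_*(K,X;M)=0$ for every local system $M$ on $K$.

By van Kampen's theorem and Theorem A, $\pi_1X$ is the colimit of the Artin groups of the finite $W_J$. This colimit is $A$. The map $\pi_1X\to\pi_1K$ is the isomorphism of Theorem A. By Whitehead's theorem, the inclusion $X\subseteq K$ is a homotopy equivalence, so $X$ is a deformation retract.

Finally, $X$ is homotopy equivalent to the Salvetti complex for every Coxeter group [PS, §5]. ∎

## 6. Proof of Proposition 5.1

### 6.1. Deforming a height function

A simplicial complex or poset is *acyclic* if its augmented integral chain complex is exact. A join with an acyclic factor is acyclic.

Let $Y$ be a simplicial complex, with the empty simplex included. Let $Y'$ be a subcomplex, possibly with no simplices at all. Let $g$ be a real function on the vertices that vanishes on a simplex $\sigma$. Define $\mathcal C(\sigma,g)$ to be the chain complex spanned by the simplices $\sigma\cup\tau\in Y\setminus Y'$ with $g<0$ on $\tau$. Its differential deletes vertices of $\tau$, and simplices of $Y'$ count as zero.

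If $\sigma\notin Y'$, this is a shift of the augmented chain complex of the *lower link* of $\sigma$. By this we mean the full subcomplex of the link on the vertices with $g<0$.

**Lemma 6.1.** *Let $g_p$ be functions vanishing on $\sigma$, depending continuously on a point $p$ of a connected space. Assume that:*

1. *each $p$ has a neighbourhood on which all but finitely many vertices stay positive;*
2. *$\mathcal C(\sigma',g_p)$ is exact whenever $\sigma'\supsetneq\sigma$ and $g_p$ vanishes on $\sigma'$.*

*Then the homology of $\mathcal C(\sigma,g_p)$ does not depend on $p$.*

*Proof.* For $q$ near $p$, every vertex with $g_p\ne0$ has the same sign under $g_q$. Filter $\mathcal C(\sigma,g_q)$ by the number of vertices at which $g_p$ vanishes. The first term is $\mathcal C(\sigma,g_p)$. The later quotients are direct sums of complexes $\mathcal C(\sigma',g_p)$, so they are exact. Thus the homology is locally constant. ∎

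### 6.2. Admissible heights

For $\rho\in V^*$ there is a map $P_\rho:W\to V$ with
$$P_\rho(ww')=P_\rho(w)+wP_\rho(w'),\qquad P_\rho(s_\beta)=\rho(\beta)\beta .$$
To construct it, adjoin to $V$ a vector $\hat\rho$ with $(\hat\rho,\nu)=\rho(\nu)$. Let $W$ act by reflections on the larger space, and put $P_\rho(w)=\hat\rho-w\hat\rho$. For a factorization of $u$ we get $P_\rho(u)=\sum\rho(\beta_i)e_i$.

Let $D$ be the cone of functionals that are positive on all $\alpha_i$. Call $\eta\in V^*$ *$\theta$-admissible* if:

- for some $\varepsilon>0$, we have $\eta(\gamma)\ge\varepsilon\operatorname{ht}\gamma$ for all but finitely many $\gamma\in\Phi^+$;
- $\eta(\gamma)>0$ for every $\gamma\in\Phi^+$ with $\theta(\gamma)=0$.

These functionals form an open convex cone $U_\theta\supseteq D$, and $U_\theta+\overline D\subseteq U_\theta$. If $W$ is infinite, then $0\notin U_\theta$. Restriction to $V_u$ takes admissible functionals to admissible functionals for $W_u$.

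For $(\eta,\rho)\in U_\theta\times D$, define the *height*
$$h(w)=\eta(P_\rho(w)).$$
A reduced word gives $h(w)=\sum_j\rho(\alpha_{i_j})\eta(\gamma_j)$. So $h(w)$ tends to infinity with the Coxeter length of $w$, locally uniformly in $(\eta,\rho)$. This supplies hypothesis 1 in every use of Lemma 6.1 below.

If $\theta\in\Theta(u)$, then $\theta$ does not vanish on $N(u)$. So $u$ maps the positive roots killed by $\theta u$ bijectively to the positive roots killed by $\theta$. The first admissibility condition is $W$-invariant. Following edge paths, we get
$$\eta\in U_\theta\iff\eta w\in U_{\theta w}\qquad\text{for every vertex }w\text{ of }L_\theta.\tag{6.1}$$
We may therefore translate any vertex $w$ of $L_\theta$ to $1$. This replaces $(\theta,\eta,\rho)$ by $(\theta w,\eta w,\rho)$ and changes heights by a constant.

### 6.3. The inner part of a link

**Lemma 6.2.** *Let $\theta\in\Theta(u)$. Let $h$ be the height on $W_u$ defined by a nonzero $\theta$-admissible $\eta\in V_u^*$ and by a $\rho\in V_u^*$ that is positive on $\Delta_u$. If $h(u)=0$, then the poset*
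$$\Pi^-=\{z\in\Pi_\theta(u):h(z)<0\}$$
*is acyclic.*

*Proof.* By Lemma 4.3(b) we may assume $u=c$. We use induction on $n$. The hypotheses cannot hold when $n\le1$.

**The case $n=2$.** The factorizations of $c$ are $(s_1,s_2)$ and one further factorization for each pair of angularly consecutive positive roots. Write $\theta=\langle\nu,\cdot\rangle$, where $\nu$ lies in the open cone spanned by $\alpha_1,\alpha_2$. A factorization is $\theta$-positive exactly when $\nu$ lies in the open cone spanned by its roots.

So $\Pi_\theta(c)$ contains $s_1$ and at most one other reflection. It does contain another if $W$ is finite and $\theta$ is generic. Indeed, by Lemma 2.1(a), $\nu$ is then not proportional to a root.

We have
$$0=h(c)=\rho(\alpha_1)\eta(\alpha_1)+\rho(\alpha_2)\eta(s_1\alpha_2),$$
and $s_1\alpha_2$ is the positive root next to $\alpha_1$. So $\eta(\alpha_1)\ne0$, and $\eta$ has the opposite sign on every other positive root.

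If $\eta(\alpha_1)<0$, then $\Pi^-=\{s_1\}$. If $\eta(\alpha_1)>0$, then admissibility forces $W$ to be finite. Since $\theta(\alpha_1)>0$, it also forces $\theta$ to be generic. Then $\Pi^-$ consists of the other reflection. In both cases $\Pi^-$ is a point.

**The case $n\ge3$.** Consider the parameter space
$$\Omega=\{(\eta,\rho)\in U_\theta\times D:\ \eta\ne0,\ \eta(P_\rho(c))=0\}.$$
Fix $\eta_0\in D$. By (6.1), both $\eta_0$ and $\eta_0c^{-1}$ lie in $U_\theta$. They have opposite signs on $P_\rho(c)$. So the fibre of $\Omega$ over each $\rho$ is a nonempty open convex subset of a space of dimension $n-1\ge2$, with at most one point removed. The projection $\Omega\to D$ is open and has nonempty connected fibres. Hence $\Omega$ is connected.

Apply Lemma 6.1 to the order complex of $\Pi_\theta(c)\setminus\{1,c\}$, with $\sigma$ empty and no simplices in $Y'$. To check hypothesis 2, suppose $h$ vanishes on a chain $1=z_0<\dots<z_r=c$ with $r\ge2$. Put $x_i=z_{i-1}^{-1}z_i$. The lower link is the join of the posets $\Pi^-$ for the data $(x_i,\theta z_{i-1},\eta z_{i-1},\rho)$. Since $V=\bigoplus z_{i-1}V_{x_i}$, some $\eta z_{i-1}$ is nonzero on $V_{x_i}$. That factor is acyclic by induction.

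It therefore suffices to treat one point of $\Omega$. Take $\eta=\eta_0s_1$. It is admissible because $s_1\in\Pi_\theta(c)$. It is negative on $\alpha_1$ and positive on all other positive roots. So we can choose $\rho\in D$ with $h(c)=0$, and then $s_1\in\Pi^-$.

If $z\in\Pi^-$, then $\eta$ is negative on some edge vector of a simple factorization of $z$. That vector must be $\alpha_1$, so $s_1\le z$. Thus $\Pi^-$ has a least element and is acyclic. ∎

### 6.4. The outer part of a link

For an edge $(w,w')$ of $\widehat K_\theta$, let $\operatorname{Out}(w,w')$ be the part of its link spanned by the vertices that come before $w$ or after $w'$. Let $\operatorname{In}(w,w')$ be the part spanned by the vertices in between. The latter is the order complex of the proper part of $w\,\Pi_{\theta w}(w^{-1}w')$. By two out of three, for $d\ge1$,
$$\operatorname{lk}(w_0,\dots,w_d)=\operatorname{In}(w_0,w_1)*\dots*\operatorname{In}(w_{d-1},w_d)*\operatorname{Out}(w_0,w_d).\tag{6.2}$$

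**Lemma 6.3.** *Let $(w,wu)$ be an edge of $L_\theta$ with $u$ sincere. Let $(\eta,\rho)\in U_\theta\times D$, where $\eta\ne0$ and $\eta$ vanishes on $wV_u$. Then the full subcomplex of $\operatorname{Out}(w,wu)$ on the vertices of height less than $h(w)=h(wu)$ is acyclic.*

*Proof.* Put $v=cu^{-1}$. By Lemma 4.3(a) we may translate so that the edge is $(v,c)$ and $\theta\in\Theta(v)$. Since $V=V_v\oplus vV_u$, the functional $\eta$ is nonzero on $V_v$. Put $\Pi=\Pi_\theta(v)$.

**Step 1: the complex.** For elements of $NC$, an identity $c=xyuy'$ with additive lengths is equivalent to the identity $v=(cy'c^{-1})xy$ with additive lengths. So the simplices of $\widehat K$ in which $v,c$ are consecutive vertices are
$$(z_1,\dots,z_p,\ v,\ c,\ z'_1c,\dots,z'_qc),\qquad 1<z'_1<\dots<z'_q\le z_1<\dots<z_p<v,$$
with all $z_i,z'_j\in[1,v]$. Either list may be empty; if $p=0$ we only require $z'_q\le v$.

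By two out of three, a vertex $z$ before $v$ belongs to $\operatorname{Out}(v,c)$ exactly when $z\in\Pi$. We claim that the same holds for a vertex $zc$ after $c$.

The map $t\mapsto c^{-1}tc$ takes factorizations of $v$ to factorizations of $v'=u^{-1}c$. By Lemma 4.2(b), it acts on their positive roots, and so on their edge vectors, by $c^{-1}$. Hence it matches $\theta$-positive factorizations of $v$ with $\theta c$-positive factorizations of $v'$.

Appending one of the latter to a simple factorization of $u$ gives a $\theta v$-positive factorization of $c$. So $\theta c\in\Theta(v')$ by Lemma 3.1. Lemma 4.3(b) now gives $\Pi_{\theta c}(v')=c^{-1}\Pi c$, which proves the claim.

Write $z^-$ for the vertex $z$ and $z^+$ for the vertex $zc$. Then $\operatorname{Out}(v,c)$ is the order complex of the product poset $\Pi\times\{+<-\}$ with $1^+$ and $v^-$ removed. The heights relative to our edge are
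$$g(z^-)=h(z)-h(v),\qquad g(z^+)=\eta(P_{\rho'}(z)),\qquad\text{where }\rho'=\rho c^{-1}.$$
By Lemma 4.2(b), $\rho'$ is positive on $\Delta_v$.

**Step 2: deformation.** Move $\rho'$ along the segment to $\rho$, keeping the values $g(z^-)$ fixed. Discard the vertices $z^-$ with $g(z^-)=0$ and the vertices $z^+$ with $\eta|_{V_z}=0$, since they are never negative.

A remaining nonempty simplex on which $g$ vanishes has a least vertex of the form $z^+$. Its lower link has, as a join factor, the poset $\Pi^-$ for the data $(z,\theta,\eta,\rho')$. That poset is acyclic by Lemma 6.2. So by Lemma 6.1 we may assume $\rho'=\rho$, and then $g(z^+)=h(z)$.

**Step 3: contraction.** Let $Q$ be the poset of negative vertices.

- If $h(v)<0$, then $z^-\in Q$ implies $z^+\in Q$. The order-preserving map $z^\pm\mapsto z^+$ lies below both the identity and the constant map to $v^+\in Q$. So $Q$ is contractible.
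- If $h(v)>0$, the dual argument applies, using $z^\pm\mapsto z^-$ and $1^-\in Q$.
- If $h(v)=0$, then $Q=\{z\in\Pi:h(z)<0\}\times\{+<-\}$. This is acyclic by Lemma 6.2. ∎

### 6.5. Conclusion

Assume that $W$ is infinite, and form the complexes $\mathcal C$ for the pair $(Y,Y')=(L_\theta,\partial L_\theta)$.

**Lemma 6.4.** *Let $(\eta,\rho)\in U_\theta\times D$. If $h$ has a constant value $r$ on a nonempty simplex $\sigma$ of $L_\theta$, then $\mathcal C(\sigma,h-r)$ is exact.*

*Proof.* Translate so that $\sigma=(1,w_1,\dots,w_d)$. Then $r=0$. Let $u$ be the last vertex of $\sigma$.

Suppose $u$ is sincere. Then $\sigma\notin\partial L_\theta$, and we must show that the lower part of the join (6.2) is acyclic. If $\eta|_{V_u}\ne0$, one of the inner factors is acyclic by Lemma 6.2. Otherwise the outer factor is acyclic by Lemma 6.3. Here $\eta\ne0$ because $W$ is infinite.

For the remaining simplices we use downward induction on $\dim\sigma\le n$. Suppose $u\le c_J$ with $J\ne S$. Define $\omega\in\overline D$ by $\omega(\alpha_j)=0$ for $s_j\in J$ and $\omega(\alpha_j)=1$ otherwise. For $\lambda\ge0$ the functional $\eta+\lambda\omega$ is admissible, and its height $h_\lambda$ vanishes on $\sigma$. By induction and Lemma 6.1, the homology of $\mathcal C(\sigma,h_\lambda)$ does not depend on $\lambda$.

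We have $\omega(P_\rho(w))>0$ for all $w\notin W_J$, and only finitely many $w$ have $h(w)\le0$. So for large $\lambda$, every vertex of negative height lies in $W_J$. By Lemma 4.2(c), a simplex with all its vertices in $W_J$ lies in $\partial L_\theta$. Hence $\mathcal C(\sigma,h_\lambda)=0$ for large $\lambda$. ∎

**Proof of Proposition 5.1.** Fix $\eta,\rho\in D$. The sublevel sets of $h$ are finite. Filter $C_\bullet(L_\theta,\partial L_\theta)$ first by the largest height in a simplex, and then by the number of vertices attaining it. This filtration is exhaustive and bounded below. Its quotients are direct sums of the exact complexes of Lemma 6.4. ∎

This completes the proof of Theorem B.

## 7. Proof of Theorem C

An *EL-labelling* labels the cover relations by elements of a totally ordered set, so that each interval has exactly one increasing maximal chain, and that chain is lexicographically first.

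Choose $\xi\in V^*$ so that the slope $\mu(\gamma)=\xi(\gamma)/\operatorname{ht}\gamma$ is injective on $\Phi^+$. Order $\Phi$ by listing first the negative roots by decreasing slope, and then the positive roots by increasing slope. Label the cover $x\lessdot xt$ by the root $x\beta_t$. The label is negative exactly when the step goes down in the Bruhat order.

**A normal form for intervals.** Fix $x<z$ in $NC$, and put $u=x^{-1}z$ and $k=|u|$. Let $m=xg$ be a shortest element of the coset $xW_u$, so that $m\Phi_u^+\subseteq\Phi^+$.

We claim that $N(g)\cap\Phi_u\subseteq N(u)$. Let $\gamma\in N(g)\cap\Phi_u$, so that $x\gamma<0$. If $\gamma'=u^{-1}\gamma$ were positive, it would lie in $N(z^{-1})\cap\Phi_u$. Lemma 4.2(a), applied to $(W_z,z^{-1})$ and $u^{-1}$, would then give $\gamma=u\gamma'<0$. This is a contradiction.

So $g$ is a prefix of a reduced word for $u$ in $W_u$. Write $u=r_1\cdots r_k$ and $g=r_1\cdots r_p$, and put
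$$q=r_p\cdots r_1,\qquad q'=r_{p+1}\cdots r_k .$$
The maximal chains of $[x,z]$ are the translates by $m$ of the $k$-step reflection paths from $q$ to $q'$ in $W_u$. A step has a negative label exactly when it reduces length in $W_u$.

An increasing chain first descends and then ascends. By the strong exchange property, it deletes letters of $q$ one at a time, and then inserts letters of $q'$ one at a time. Since $q$ and $q'$ have no letter in common, it turns at the identity.

**The induction.** We show that $[x,z]$ has an atom $x_0$ of least label, and that:

1. every atom of $[x_0,z]$ has a larger label than $x\lessdot x_0$;
2. if an increasing chain starts with $x\lessdot x'$ and $x'\ne x_0$, then some atom of $[x',z]$ has a smaller label than $x\lessdot x'$.

By induction on $k$, these statements show that always choosing the least label gives the unique increasing chain. Write $\mu'(\gamma)=\mu(m\gamma)$ for $\gamma\in\Phi_u^+$.

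*Case $p>0$.* Let $\gamma_1,\dots,\gamma_p$ be the roots of the word $q$ in $W_u$. The atoms with negative labels are $ms_{\gamma_i}q$, with labels $-m\gamma_i$. An increasing chain starts with one of them. The atom $x_0$ corresponds to the largest $\mu'(\gamma_i)$.

The inversions of $s_{\gamma_i}q$ in $W_u$ are
$$\gamma'_j=\gamma_j\quad(j<i),\qquad\gamma'_j=\gamma_j-(\gamma_i,\gamma_j)\gamma_i\quad(j>i).$$
Here $(\gamma_i,\gamma_j)\ge0$, because the letters of $q$ are distinct. So $\mu'(\gamma'_j)-\mu'(\gamma_i)$ has the same sign as $\mu'(\gamma_j)-\mu'(\gamma_i)$. This gives both statements.

*Case $p=0$.* Now $m=x$. The minimum of $\mu'$ on $\Phi_u^+$ is attained at some $a\in\Delta_u$, and $x_0=xs_a$. Statement 1 holds because $s_a$ permutes $\Phi_u^+\setminus\{a\}$.

In statement 2 we have $x'=xs_{a'}$ with $a'\in\Delta_u\setminus\{a\}$. The subword of $u$ on $s_a$ and $s_{a'}$ gives an atom of $[x',z]$. Its label is $x(a+\kappa a')$ for some $\kappa\ge0$, and this has smaller slope than $xa'$.

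So our labelling is an EL-labelling.

**The homotopy type.** Let $B$ be a finite lower ideal of the Bruhat order containing $x$ and $z$. Increasing chains descend and then ascend in the Bruhat order. So $[x,z]\cap B$ contains the increasing chain between any two of its comparable elements. It is therefore a finite graded poset of rank $k$ with an EL-labelling, and its proper part is $(k-3)$-connected [Bj].

The proper part of $[x,z]$ is the directed union of these complexes. It is $(k-3)$-connected and has dimension $k-2$, so it is homotopy equivalent to a wedge of $(k-2)$-spheres. ∎
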